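\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\cc}{\mathsf c}
\newcommand{\nn}{\mathsf n}
\newcommand{\ee}{\mathfrak e}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Tagged Particle in Lattice Gases]{Nonequilibrium Central Limit Theorem for a Tagged Particle in One-Dimensional Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonequilibrium functional central limit theorem for the currents and for the position of a tagged particle in every one-dimensional nearest-neighbor exclusion process whose rates are positive, local, translation invariant and reversible for a finite range Hamiltonian. No gradient condition is assumed, and the initial state need not be a local equilibrium.
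\end{abstract}

\maketitle

\section{Introduction}

Particles on a line which cannot overtake each other are expected to have Gaussian fluctuations of order $t^{1/4}$. The limit should depend on the interaction only through the diffusion coefficient and the compressibility \cite{kms}.

The rigorous theory concerns mostly the symmetric simple exclusion process. In equilibrium, Arratia \cite{a} proved the central limit theorem and Peligrad and Sethuraman \cite{ps} its functional form. Tsunoda \cite{ts} treated all particles jointly. Out of equilibrium, Jara and Landim \cite{jl} proved convergence of the finite dimensional distributions of the current and of the tagged particle, starting from a product measure whose profile has four bounded derivatives. Erhard, Franco and Xu \cite{efx} obtained tightness of the current, and Vandenberg-Rodes \cite{vr} a central limit theorem for the current from general initial configurations. These nonequilibrium proofs rest on duality or on negative dependence, which are lost when the rates depend on the neighboring sites.

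For interacting dynamics less is known, even about the density. Nonequilibrium fluctuations were derived for gradient systems by Chang and Yau \cite{cy}, Jara and Menezes \cite{jm}, and Landim and Sethuraman \cite{ls}. Most lattice gases, however, are not gradient. Their hydrodynamic limit is due to Funaki, Uchiyama and Yau \cite{fuy} for Bernoulli measures and to Varadhan and Yau \cite{vy} for Gibbs measures. The sharpest estimate we know in the literature is that of Funaki, Gu and Wang \cite{fgw}. It gives a small polynomial rate of convergence, for Bernoulli measures on the torus and initial states close to a smooth local equilibrium.

This article extends the theorem of Jara and Landim to all reversible nearest-neighbor lattice gases on $\bb Z$ with positive, local, translation invariant rates. Kawasaki dynamics at any positive temperature is included. Convergence holds in path space, the profile need only be measurable, and the initial configuration may be deterministic. We also obtain the optimal error $t^{1/4}$ in the hydrodynamic limit of the current, uniformly over all initial configurations.

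As in \cite{a,jl}, the position of the particle is read from the currents. The main task is to write the instantaneous current as the sum of a time derivative, a gradient, and an error which is negligible at the scale of fluctuations. We show that a function of $R$ sites with mean zero at every density, evolved for a time of order $R^2$, becomes a gradient plus a function of about $KR$ sites which is smaller by almost $K^{-3}$. Only a qualitative equilibrium result is needed for this step, and iteration makes it quantitative. This use of compactness goes back to Avellaneda and Lin \cite{al}.

The proof has three parts. Section \ref{sec3} contains a locality estimate and a local equilibrium bound valid for every initial configuration. Section \ref{sec4} carries out the iteration. In Section \ref{sec5} we linearize around the hydrodynamic equation, using mesoscopic blocks and the logarithmic Sobolev inequality in the spirit of \cite{cy}. The results on the tagged particle follow in Section \ref{sec6}. The Appendix states the classical facts we use, (G1)--(G5) on Gibbs measures and (P1)--(P3) on parabolic equations.

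\section{Notation and Results}

Configurations are elements $\eta$ of $\{0,1\}^{\bb Z}$. Let $(\tau_xf)(\eta)=f(\eta(x+\cdot))$, $\tau=\tau_1$, and $\nabla_xf(\eta)=f(\sigma^{x,x+1}\eta)-f(\eta)$, where $\sigma^{x,x+1}$ exchanges $\eta(x)$ and $\eta(x+1)$. Fix a local function $\mathfrak h$, with formal Hamiltonian $H=\sum_x\tau_x\mathfrak h$. Fix also a strictly positive local function $\cc$ satisfying detailed balance, $\cc\circ\sigma^{0,1}=\cc\,e^{\nabla_0H}$. The lattice gas $\eta_t$ has generator
$$
\mc Lf=\sum_{x\in\bb Z}\cc_x\nabla_xf\;,\qquad \cc_x=\tau_x\cc\;.
$$
Its semigroup is $P_t$, and $\bb E_\eta$ is the expectation starting from $\eta$. Time is not speeded up. Simple exclusion is the case $\mathfrak h=0$, $\cc=1$.

Let $\nu_\rho$ be the Gibbs measure of density $\rho$, $\lambda$ its chemical potential and $E_\rho$ its expectation. Write $\tilde f(\rho)=E_\rho f$. The compressibility and the diffusion coefficient are
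$$
\chi(\rho)=\sum_x\Cov_\rho(\eta(0),\eta(x))\;,\qquad
D(\rho)=\frac1{2\chi(\rho)}\inf_{F\text{ local}}E_\rho[\cc\,\Theta_F^2]\;,
$$
where $\Theta_F=\eta(0)-\eta(1)+\nabla_0\sum_x\tau_xF$. For $\mathfrak h=0$, $D$ is smooth \cite{b}. In general the following is enough for us.

\begin{proposition}\label{pD}
$D$ extends to a strictly positive function on $[0,1]$ which is H\"older continuous of every order $\alpha<1$.
\end{proposition}

Let $J_{x,x+1}(t)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. The height function is defined by
$$
h_t(0)=-J_{0,1}(t)\;,\qquad h_t(x)-h_t(x-1)=\eta_t(x)\;,
$$
so that $J_{x,x+1}(t)=h_0(x)-h_t(x)$. After linear interpolation, $h_t$ belongs to the set $\mc U$ of nondecreasing $1$-Lipschitz functions on $\bb R$. For $u_0\in\mc U$, let $S_tu_0\in\mc U$ be the solution of
\begin{equation}\label{pde}
\partial_tu=\partial_x\Phi(\partial_xu)\;,\qquad \Phi(\rho)=\int_0^\rho D\;,
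\end{equation}
with initial value $u_0$. The density $\rho=\partial_xu$ solves $\partial_t\rho=\partial_x(D(\rho)\partial_x\rho)$.

\begin{theorem}\label{t1}
There is $c>0$ such that for every configuration $\eta$, $t\ge0$ and $x\in\bb R$,
$$
\bb E_\eta\exp\Big\{c\,\frac{|h_t(x)-S_th_0(x)|}{(1+t)^{1/4}}\Big\}\le2\;.
$$
\end{theorem}

For the central limit theorems we consider a sequence of initial laws indexed by $N$. Let $C_*$ be the space of continuous functions $\zeta$ such that $e^{-|x|}\zeta(x)$ vanishes at infinity, with norm $\sup e^{-|x|}|\zeta(x)|$.

\smallskip
\noindent{\bf (H)} There are deterministic $u_0^N\in\mc U$ with $u^N_0(0)=0$, converging pointwise to some $u_0$, such that $\zeta^N=N^{-1/2}\{h_0(N\,\cdot)-Nu_0^N\}$ converges in law in $C_*$ to some $\zeta$.

\begin{remark}\label{rem}
Any deterministic sequence of configurations whose empirical measures converge vaguely satisfies {\rm (H)}, with $u_0^N=N^{-1}h_0(N\,\cdot)$ and $\zeta=0$. So does the product measure with a Lipschitz profile $\rho_0:\bb R\to[0,1]$, with or without a particle placed at the origin. In that case $u_0^N(x)=\int_0^x\rho_0$, and by Donsker's theorem and Doob's inequality $\zeta$ is a two-sided Brownian motion with variance $\rho_0(1-\rho_0)\,dx$.
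\end{remark}

Let $\rho(t,x)=\partial_xS_tu_0(x)$, and let $\Gamma(t,x;s,y)$ be the fundamental solution of $\partial_t-\partial_xD(\rho)\partial_x$. Given a space-time white noise $\xi$ independent of $\zeta$, set
$$
Z(t,x)=\int\Gamma(t,x;0,y)\zeta(y)\,dy+\int_0^t\!\!\int\Gamma(t,x;s,y)\sqrt{2(\chi D)(\rho(s,y))}\;\xi(ds\,dy)\;.
$$

\begin{theorem}\label{t2}
Under {\rm (H)}, $Z^N(t,x)=N^{-1/2}\{h_{tN^2}(Nx)-NS_tu_0^N(x)\}$ converges in law to $Z$, uniformly on compact subsets of $[0,\infty)\times\bb R$.
\end{theorem}

Thus the centered and rescaled currents converge jointly to $Z(0,x)-Z(t,x)$, and the exponent $1/4$ in Theorem \ref{t1} cannot be lowered.

Suppose now that $\eta_0(0)=1$, and let $X_t$ be the position of this particle. Assume that $u_0$ takes both signs, that is, the profile has positive mass on each side of the origin. Then for $t>0$ the function $S_tu_0$ has a unique zero $x_t$, which solves $\dot x_t=-(D(\rho)\partial_x\rho/\rho)(t,x_t)$. For large $N$, let $x_t^N$ be the zero of $S_tu_0^N$. Put $x_0=x_0^N=0$.

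\begin{theorem}\label{t3}
Assume {\rm (H)}, that $\eta_0(0)=1$, and that $u_0$ takes both signs. Then $X_{tN^2}/N\to x_t$ in probability, and
$$
\frac{X_{tN^2}-Nx_t^N}{\sqrt N}\;\longrightarrow\;W_t=-\frac{Z(t,x_t)}{\rho(t,x_t)}
$$
in law, both uniformly on compact subsets of $(0,\infty)$. If $(u_0^N)'\ge c>0$ on a fixed neighborhood of the origin, both hold on compact subsets of $[0,\infty)$, with $W_0=0$.
\end{theorem}

If $\zeta$ is centered Gaussian, so is $W$, and for $0<s\le t$
\begin{align*}
\rho(s,x_s)\rho(t,x_t)E[W_sW_t]&=\iint\Gamma(s,x_s;0,y)\Gamma(t,x_t;0,z)E[\zeta(y)\zeta(z)]\,dy\,dz\\
&\quad+2\int_0^s\!\!\int\Gamma(s,x_s;r,y)\Gamma(t,x_t;r,y)(\chi D)(\rho(r,y))\,dy\,dr\;.
\end{align*}
For simple exclusion and the product measures of Remark \ref{rem}, this is the covariance of \cite{jl}.

\section{Locality and Local Equilibrium}\label{sec3}

Constants $c,C$ never depend on the density or on the initial configuration. The lengths $R,m,L,\ell$ are powers of $2$. Let $\Lambda_R=(-R/2,R/2]\cap\bb Z$, and let $\mc F_R$ be the space of functions of the sites in $\Lambda_R$. Set $A_R=R^{-1}\sum_{x\in\Lambda_R}\tau_x$, and let $\eta^R$ be the density in $\Lambda_R$.

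The norm of $L^p(\nu_\rho)$ is $\|\cdot\|_{p,\rho}$, and $\|\cdot\|_p=\sup_\rho\|\cdot\|_{p,\rho}$. The largest change of $f$ under the flip of one site is $\Lip f$. We put $\mc C(f)=\sum_b\cc_b(\nabla_bf)^2$. A local function is \emph{centered} if $\tilde f$ vanishes identically. Examples are $\mc LF$, $(1-\tau)k$ and the current $j=\cc\,\{\eta(0)-\eta(1)\}$.

Fix $r$ such that $\mathfrak h$ and $\cc$ depend on an interval of $r$ sites containing $0$ and $1$. All boxes supporting functions are taken large compared with $r$. For an interval $\Lambda$, remove $r$ sites at each end to obtain $\Lambda^\circ$. Let $Q_\Lambda$ be the conditional expectation given the number of particles in $\Lambda^\circ$ and the configuration outside $\Lambda^\circ$. It does not depend on $\rho$. We write $Q_m=Q_{\Lambda_m}$. The dynamics restricted to the bonds in $\Lambda_m^\circ$ has generator $\mc L_m$ and semigroup $P_t^m$. It preserves $\mc F_m$ and is reversible for every $\nu_\rho$.

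The first lemma is a variant of the cutoff estimate of \cite{jlqy}.

\begin{lemma}\label{loc}
For $g\in\mc F_R$, $m\ge2R$ and $2\le p<\infty$,
\begin{align*}
\|(P_t-P_t^m)g\|_{p,\rho}&\le Ce^{-c\min(m,m^2/t)/p}\|g\|_{p,\rho}\;,\\
\|(P_t-P_t^m)g\|_\infty&\le Ce^{Ct-cm}\|g\|_\infty\;.
\end{align*}
\end{lemma}

\begin{proof}
The second bound is the usual finite speed of propagation. By the Riesz--Thorin theorem, it suffices to prove the first for $p=2$.

Enlarge $\Lambda_R$ by $2rn$ sites on each side to get $\Lambda^{(n)}$, and let $E_n$ be the conditional expectation given these sites. For large $m$, take $n_0\ge cm$ with $\Lambda^{(n_0+1)}\subset\Lambda_m$. For $\|f\|_{2,\rho}=1$ put $w=(P_t-P_t^m)f$ and
$$
a_n=\|E_nw\|_{2,\rho}^2\;,\qquad I_n=\sum_{b\subset(\Lambda^{(n)})^\circ}\|\nabla_bE_nw\|_{2,\rho}^2\;.
$$
By duality we need only bound $a_0$. For $n\le n_0$ the two generators agree on $E_nw$, so
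$$
a_n'=-\sum_bE_\rho[\cc_b\,\nabla_bE_nw\,\nabla_bE_{n+1}w]\;.
$$
For the bonds in $I_n$, $\nabla_b$ commutes with $E_n$, and they contribute at most $-cI_n$. For the boundedly many other bonds touching $\Lambda^{(n)}$ we have $\|\nabla_bE_{n+1}w\|^2\le I_{n+1}-I_n$ and $\|\nabla_bE_nw\|\le\|\nabla_bE_{n+1}w\|+C(a_{n+1}-a_n)^{1/2}$. Hence, for $A\ge1$,
$$
a_n'\le-cI_n+CA(I_{n+1}-I_n)+A^{-1}(a_{n+1}-a_n)\;.
$$
Let $\theta=c_1/A$ with $c_1$ small, and $a=\sum_{n\le n_0}\theta e^{-\theta n}a_n$. Summation by parts gives
$$
a'\le C\theta^2a+Ce^{-\theta n_0}(I_{n_0+1}+\theta^2)\;.
$$
Since $a(0)=0$ and $\int_0^\infty I_{n_0+1}\,dt\le C$, we get $a(t)\le Ce^{C\theta^2t-\theta n_0}$. Choose $\theta=c_2\min(1,n_0/t)$ with $c_2$ small. If $\theta n_0\ge1$, then $a_0\le Ca$ and we are done. Otherwise the claim is trivial.
\end{proof}

When $\mathfrak h\ne0$, a centered function need not have zero canonical expectations. They are nevertheless very small.

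\begin{lemma}\label{can}
If $U\in\mc F_R$ is centered and $m\ge2R$, then $\|Q_mU\|_\infty\le Ce^{-cm}\|U\|_\infty$.
\end{lemma}

\begin{proof}
Let $\|U\|_\infty=1$. Fix the boundary condition and a value $n_0$ of the number $\nn$ of particles in $\Lambda_m^\circ$. If the box is empty or full, $Q_mU$ equals $\tilde U(0)=0$ or $\tilde U(1)=0$. Otherwise take the finite volume Gibbs measure with $E\nn=n_0$, and set $f(z)=E[Ue^{z(\nn-n_0)}]$.

By (G1), $|f(z)|\le e^{Cm\chi|z|^2}$ for $|z|\le2\pi$. For real $z$ there is an extra factor $Ce^{-cm}$, since $z$ shifts the chemical potential and $U$ is centered. The two constants theorem in a half disc of radius $2|\theta|$ gives
$$
|f(i\theta)|\le Ce^{-cm+Cm\chi\theta^2}\;,\qquad|\theta|\le\pi\;.
$$
Also $|f(i\theta)|\le e^{-cm\chi\theta^2}$ by (G2). Together these give $|f(i\theta)|\le Ce^{-cm}$. Integrate in $\theta$ and divide by $2\pi P[\nn=n_0]\ge cm^{-1/2}$.
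\end{proof}

For centered $U$, consider the decompositions $U=\sum_mU_m$ with $U_m\in\mc F_m$, $Q_mU_m=0$ and $\|U_m\|_\infty$ exponentially decaying. Let $\delta_\rho(U)$ be the infimum of $\sum_mm^{3/2}\|U_m\|_{2,\rho}$ over them. It is a seminorm. Telescoping $Q_mU$ gives
\begin{equation}\label{delta}
\delta_\rho(U)\le m^{3/2}\|U\|_{2,\rho}+Ce^{-cm}\|U\|_\infty\;,\qquad U\in\mc F_R,\ m\ge2R\;.
\end{equation}
By the spectral gap (G4),
\begin{equation}\label{gap}
|E_\rho[U_mf]|\le Cm\|U_m\|_{2,\rho}\Big(\sum_{b\subset\Lambda_m}\|\nabla_bf\|_{2,\rho}^2\Big)^{1/2}.
\end{equation}
In particular the $H_{-1}$ norm of $\sum_xG_x\tau_xU$ is at most $C\delta_\rho(U)\|G\|_{\ell^2}$.

We shall study decompositions of the current into local functions,
\begin{equation}\label{fd}
j=-\mc LF+(1-\tau)k+\ee\;.
\end{equation}

\begin{lemma}\label{ident}
If \eqref{fd} holds, then
$$
|\tilde k'(\rho)-D(\rho)|\le C\chi^{-1/2}\delta_\rho(\ee)\;,\qquad
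0\le E_\rho[\cc\,\Theta_F^2]-2\chi D\le C\delta_\rho(\ee)^2\;.
$$
Moreover $c\le D\le C$, and $D$ has limits at $0$ and $1$.
\end{lemma}

\begin{proof}
Take the covariance of \eqref{fd}, term by term, with the formal sum $\Xi=a\sum_yy\eta(y)+\sum_x\tau_xF'$, where $F'$ is local. Reversibility and \eqref{gap} give
$$
\tfrac12E_\rho[\cc\,\Theta_F\nabla_0\Xi]=a\chi\tilde k'(\rho)+O\big(\delta_\rho(\ee)\|\nabla_0\Xi\|_{2,\rho}\big)\;.
$$
Let $\Theta_*$ be the element of least norm in the closure of $\{\Theta_{F'}\}$ in $L^2(\cc\,\nu_\rho)$. Then $E_\rho[\cc\,\Theta_F\Theta_*]=E_\rho[\cc\,\Theta_*^2]=2\chi D\le C\chi$. The first bound follows with $a=1$ and $\nabla_0\Xi\to\Theta_*$. The second follows with $a=0$ and $\nabla_0\Xi\to\Theta_F-\Theta_*$.

For $a=1$ the covariance of $\eta(0)-\eta(1)$ with $\Xi$ is $-\chi$, so \eqref{gap} also gives $D\ge c\chi$. Finally let $D_0$ be the jump rate of an isolated particle, and take $F=0$, $k=D_0\eta(0)$. Then $\ee$ vanishes unless two particles are near the origin, so $\|\ee\|_{2,\rho}\le C\rho$. By \eqref{delta} with $m$ of order $\log(1/\rho)$, $\delta_\rho(\ee)=o(\sqrt\chi)$ as $\rho\to0$. Thus $D(0+)=D_0>0$. Exchanging particles and holes treats $\rho\to1$.
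\end{proof}

The next lemma is a form of Varadhan's fluctuation-dissipation relation \cite{fuy,vy}. In one dimension it has a short proof.

\begin{lemma}\label{qual}
For $\rho_\infty\in[0,1)$ and $\varepsilon>0$ there is a decomposition \eqref{fd} with $\delta_\rho(\ee)\le\varepsilon\sqrt\chi$ for all $\rho>0$ near $\rho_\infty$. If $\rho_\infty=0$, one may take $F=0$ and $k=D(0)\eta(0)$.
\end{lemma}

\begin{proof}
The case $\rho_\infty=0$ was just treated. The right side of \eqref{delta} is continuous in $\rho$, so we may work at $\rho=\rho_\infty>0$.

Let $\mathsf v(f)^2=\sum_x\Cov_\rho(f,\tau_xf)$. By (G1), $\mathsf v(f)\le C\sqrt R\,\|f\|_{2,\rho}$ on $\mc F_R$. The squared $H_{-1}$ norm of $\sum_{x=1}^n\tau_xj$ is $O(n)$, so Fatou's lemma gives $\int_0^\infty\mathsf v(P_tj)^2dt<\infty$. Hence $T\log T\,\mathsf v(P_Tj)^2\to0$ along a sequence $T\to\infty$.

Take $R$ of order $C_1\sqrt{T\log T}$ with $C_1$ large, $F=\int_0^TP_t^Rj\,dt$, and
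$$
U=j+\mc LF=P_T^Rj+(\mc L-\mc L_R)F\;.
$$
Note that $\mc L=\mc L_R$ on $\mc F_{R/2}$. Lemma \ref{loc}, used with the boxes $R/2,R,2R,\dots$, gives $\mathsf v(U-P_Tj)\le T^{-2}$. Thus $R\,\mathsf v(U)\to0$.

Let $U'$ be the translate of $U$ which depends on $O(R)$ sites ending at $0$, and let $E^{\le y}$ denote conditioning on the sites $\le y$. Gordin's martingale difference \cite{g},
$$
V=\sum_{x\ge0}(E^{\le0}-E^{\le-1})\tau_xU'\;,
$$
differs from $U$ by a gradient and satisfies $\|V\|_{2,\rho}=\mathsf v(U)$. By the Markov property and (G1), both $V$ and the gradient involve $O(R)$ sites and are bounded by a power of $R$. Take $\ee=A_RV$. Then $\|\ee\|_{2,\rho}=R^{-1/2}\mathsf v(U)$, and \eqref{delta} concludes.
\end{proof}

We turn to nonequilibrium estimates. For large $N$ define the translation invariant seminorm
$$
\av V=\sup_\eta\frac1{N^3}\,\bb E_\eta\int_0^{N^2}\sum_{x=1}^N|\tau_xV|(\eta_t)\,dt\;.
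$$

\begin{lemma}\label{le}
Let $R,L\le N$ and $U\in\mc F_R$. For every $\gamma>0$,
\begin{equation}\label{le1}
\av U\le C\gamma^{-1}\big\{R^3N^{-2}+\|e^{\gamma|U|}-1\|_1\big\}\;.
\end{equation}
If $U$ is centered and $R\ge\log^2N$, then
\begin{equation}\label{le2}
\av{(A_LU)^2}\le C\|U\|_\infty^2\{R/L+R^3N^{-2}\}\;.
\end{equation}
If in addition $R\le N^{2/3}$, $\|e^{|U|/a}\|_1\le2$ and $\|U\|_\infty\le Na$, then
\begin{equation}\label{le3}
\av{A_LU}\le Ca\{R/L+R^3N^{-2}\}^{1/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
We first bound the entropy production, following Fritz \cite{f}. Let $\nu=\nu_{1/2}$, and let $f_n$ be the density with respect to $\nu$ of the law of $\eta_t$ on $[-2rn,2rn]$. By approximation we may assume $f_n>0$. Let $H_n=\int f_n\log f_n\,d\nu$. Let $I_n$ be the sum of $\int(\nabla_b\sqrt{f_n})^2d\nu$ over the bonds of $[-2rn,2rn]^\circ$; each term increases with $n$ by convexity. We have
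$$
H_n'=-\frac12\sum_b\int\cc_b\,\nabla_bf_{n+1}\,\nabla_b\log f_n\,d\nu\;.
$$
The bonds in $I_n$ contribute at most $-cI_n$. Write $f^b=f\circ\sigma^{b,b+1}$. Each of the boundedly many other bonds contributes at most
$$
C\!\int(f_{n+1}-f_{n+1}^b)_+\log_+\frac{f_n^b}{f_n}\,d\nu
\le C\|\nabla_b\sqrt{f_{n+1}}\|_{L^2(\nu)}\Big(\int f_{n+1}\frac{f_n^b}{f_n}\,d\nu\Big)^{1/2}.
$$
The last integral is bounded, because $f_n^b$ is dominated by a function of the sites in $[-2rn,2rn]$ with bounded integral. Therefore $H_n'\le-cI_n+C(I_{n+1}-I_n)^{1/2}$.

Put $I=\sum_ne^{-n/N}I_n$. By the Schwarz inequality and summation by parts,
$$
\sum_ne^{-n/N}H_n'\le-cI+C\sqrt I\le-cI/2+C\;.
$$
Since $0\le H_n\le Cn$, we get $\int_0^{N^2}I\,dt\le CN^2$. As $I_n$ is increasing, $\int_0^{N^2}I_{5N}\,dt\le CN$.

Let $\bar f$ be the density on $[-4N,4N]$ of the space-time averaged law that defines $\av\cdot$. By convexity $\int(\nabla_b\bar f^{1/2})^2d\nu\le CN^{-2}$ for each interior bond. Take $n$ disjoint translates $\Lambda$ of $\Lambda_{2R}$ in this interval. Condition on the number of particles in each $\Lambda^\circ$ and on all other sites. Then $\nu$ becomes a product measure, and by (G4) the mean conditional entropy of $\bar f$ is at most $CnR^3N^{-2}$.

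The entropy inequality with $n=1$, together with (G2), gives \eqref{le1}. The other two bounds are then immediate for $L\le2R$. For $L>2R$, $A_LU$ is an average of translates of a mean $X$ of $n=L/2R$ copies of $U$ placed in disjoint boxes. These copies are conditionally independent, and their conditional means are negligible by Lemma \ref{can}.

For \eqref{le2}, apply the entropy inequality to $cnX^2/\|U\|_\infty^2$ and use Hoeffding's inequality. For \eqref{le3}, (G2) and Bernstein's inequality bound the conditional expectation of $e^{\theta n|X|/a}$ by $Ce^{Cn\theta^2}$ for small $\theta$. Take $\theta=c(n^{-1}+R^3N^{-2})^{1/2}$.
\end{proof}

\section{Renormalization of Local Functions}\label{sec4}

Fix a small $\kappa>0$ and set $p=30/\kappa$. We write $a\prec b$ if $a\le CN^{C'\kappa}b$, where $C'$ is a numerical constant and $C$ may depend on $\kappa$ and on the model. Only finitely many $C'$ occur, and we take $\kappa$ so small that each $C'\kappa$ is below $10^{-3}$. The aim of this section is the following result.

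\begin{proposition}\label{dec}
There is a constant $R_\kappa$ with the following property. Let $N^{0.01}\le\bar R\le N^{0.48}$ and $R_\kappa\le R\le\bar R$. Let $g\in\mc F_R$ be centered, with $\|g\|_\infty\le R^{-3}$. Then $g=-\mc LF+(1-\tau)k+\ee$, where $F,k,\ee$ are local and, for all $L\le N$:
\begin{enumerate}
\item[(a)] $F\in\mc F_m$ for some $m\prec\bar R^2$, $\|F\|_\infty\prec1$ and $\av{\mc C(A_LF)}\prec1/L$. If $F'$ corresponds to a larger value of $\bar R$, then $\av{\mc C(A_L(F'-F))}\prec\bar R^{-3}/L$.
\item[(b)] $k=\sum_{m\le C\bar R}k_m$, with $k_m\in\mc F_m$ and $\Lip k_m\prec m^{-2}$.
\item[(c)] $\delta_\rho(\ee)\prec\bar R^{-3/2}$ for all $\rho$, and
$$
\av{A_L\ee}\prec\bar RN^{-2}+\bar R^{-5/2}L^{-1/2}+\bar R^{-3/2}N^{-1}\;.
$$
\end{enumerate}
\end{proposition}

It is obtained by iterating the next estimate.

\begin{lemma}\label{contr}
There is $C$ such that for every large power of two $K$ and all $R\ge R(K)$ the following holds, with $m=KR$ and $T=K^{2-2\kappa}R^2$. If $g\in\mc F_R$ is centered and $|\lambda(\rho)|\le\log m$, there is $k_\rho$ with $k_\rho,\tau k_\rho\in\mc F_m$ and
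$$
\|P_T^mg-(1-\tau)k_\rho\|_{p,\rho}\le CK^{-3+4\kappa}\|g\|_p\;.
$$
\end{lemma}

The proof is by compactness, and we first describe the limits. Consider a sequence $R\to\infty$ with densities $\rho=\rho_R\to\rho_\infty$, such that $\vartheta_R=(\chi R)^{-1/2}\to\vartheta<\infty$. Exchanging particles and holes, we may assume $\rho_\infty<1$. By (G1), the field
$$
\mc Y_R(\varphi)=\vartheta_R\sum_x\varphi(x/R)\{\eta(x)-\rho\}
$$
converges under $\nu_\rho$ to a noise $\mc Y$. This is white noise if $\vartheta=0$. Otherwise it is $\vartheta$ times a compensated Poisson process of intensity $\vartheta^{-2}$.

In both cases, square integrable functionals of $\mc Y$ have a chaos expansion $\sum_nI_n(f_n)$. The exponential vectors are
$$
\mc E(\psi)=\sum_n\frac{I_n(\psi^{\otimes n})}{n!}=\frac{e^{\mc Y(\varphi)}}{Ee^{\mc Y(\varphi)}}\;,\qquad \psi=\frac{e^{\vartheta\varphi}-1}\vartheta\;,
$$
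with $\psi=\varphi$ if $\vartheta=0$. Let $\pi_t$ be the heat kernel of $D(\rho_\infty)\partial_x^2$. The formula $\Pi_tI_n(f_n)=I_n(\pi_t^{\otimes n}*f_n)$ defines a Markov semigroup, that of the Ornstein--Uhlenbeck process or of independent Brownian particles.

A \emph{test functional} $\Psi$ is a bounded continuous function of finitely many $\mc Y(\varphi)$, with $\varphi$ piecewise continuous and compactly supported. We say that $f_R\to f$ \emph{weakly} if $E_\rho[f_R\Psi(\mc Y_R)]\to E[f\Psi(\mc Y)]$ for all $\Psi$. We say that $f_R\to f$ \emph{strongly} if
$$
\inf_\Psi\Big\{\|f-\Psi(\mc Y)\|_{L^2}+\limsup_R\|f_R-\Psi(\mc Y_R)\|_{2,\rho}\Big\}=0\;.
$$
By (G1), a weak limit of functions $f_R\in\mc F_R$ depends only on the noise in $[-1,1]$.

\begin{lemma}\label{ws}
If $f_R\in\mc F_R$ is bounded in $L^p(\nu_\rho)$ and converges weakly to $f$, then $P_{tR^2}f_R\to\Pi_tf$ strongly for every $t>0$.
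\end{lemma}

\begin{proof}
\emph{Step 1: strongly convergent sequences, with arbitrary support.} By density it suffices to treat exponential vectors with $\psi\in C_c^\infty$ small. Write $D=D(\rho_\infty)$, $\psi_s=\pi_{t-s}*\psi$ and $\varphi_s=\vartheta_R^{-1}\log(1+\vartheta_R\psi_s)$. Then
$$
\partial_s\varphi+D\varphi''=-D\vartheta_R(\varphi')^2\;.
$$
This is the Cole--Hopf duality used in \cite{klr}. Let $\mc Y_s$ be the field $\mc Y_R$ at time $sR^2$ in equilibrium. Express the increment of $\mc Y_s(\varphi_s)$ through the currents, and insert the decomposition of Lemma \ref{qual}. There are three terms.

The term $\mc LF$ gives a martingale and errors which vanish in $L^2$. The term $\ee$ is $O(\varepsilon)$ in $L^2$, by \eqref{gap} and the Kipnis--Varadhan inequality $\bb E(\int V_s\,ds)^2\le C\int\|V_s\|_{-1}^2ds$ \cite[Appendix 1]{kl}.

The gradient gives, up to a vanishing error, the time integral of the centered field of $k$ tested against $\varphi_s''$. Here $k$ may be replaced by $\tilde k'(\rho)\eta(0)$. This is an identity if $\rho_\infty=0$. Otherwise let $V=k-\tilde k(\rho)-\tilde k'(\rho)\{\eta(0)-\rho\}$. By (G3) and (G5), $\|Q_nV\|_{2,\rho}=O(1/n)$, so the field of $Q_nV$ has variance $O(1/n)$. For fixed $n$, the integrated field of $V-Q_nV$ is $O(1/R)$ by the Kipnis--Varadhan inequality.

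Let $\varepsilon\to0$ slowly with $R$. Using Lemma \ref{ident}, we obtain martingales $M$ with uniformly vanishing jumps such that, up to errors vanishing in probability,
\begin{align*}
\mc Y_t(\varphi_t)-\mc Y_0(\varphi_0)&=M_t-D\vartheta_R\int_0^t\mc Y_s((\varphi_s')^2)\,ds\;,\\
\langle M\rangle_t&=\vartheta_R^2\int_0^t\sum_x\varphi_s'(x/R)^2\,\tau_x(\cc\,\Theta_F^2)\,ds\\
&=2D\int_0^t\Big\{\int(\varphi_s')^2+\vartheta_R\mc Y_s((\varphi_s')^2)\Big\}ds\;.
\end{align*}
If $\vartheta=0$, the last equality is the law of large numbers. If $\vartheta>0$, it holds because $F=0$, each isolated particle contributes $2D(0)$, and close pairs are negligible.

Let $\mc E_s=e^{\mc Y_s(\varphi_s)}/\bb Ee^{\mc Y_s(\varphi_s)}$. In the limit, the logarithm of the denominator has derivative $D\int(\varphi_s')^2$. So $\log(\mc E_t/\mc E_0)-M_t+\langle M\rangle_t/2\to0$. Hence $\mc E_t-\mc E_0\mc Z\to0$ in probability, where $\mc Z>0$ is the Dol\'eans exponential of $M$ at time $t$. Both terms have mean one and $\mc E_t$ has bounded moments, so the convergence holds in $L^1$. Conditioning on time $0$ gives $\bb E[\mc E_t|\eta_0]-\mc E_0\to0$ in $L^1$, and therefore in $L^2$. This is the claim.

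\emph{Step 2: compactness.} By truncation and extraction of subsequences we may assume $f_R$ uniformly bounded. Subtract a bounded sequence in $\mc F_{4R}$ which converges strongly to $f$. It remains to show that $\|P_{tR^2}f_R\|_{2,\rho}\to0$ for bounded $f_R\in\mc F_{4R}$ converging weakly to $0$.

Partition $\bb Z$ into intervals $\Lambda$ of length $\varepsilon R$, and let $Q$ be the product of the $Q_\Lambda$. Define $Q'$ in the same way for the partition shifted by $\varepsilon R/2$. By (G4) and the spectral theorem, $P_{tR^2}(1-Q)$ and $P_{tR^2}(1-Q')$ have norm at most $C\varepsilon/\sqrt t$. So it suffices to show that $Q'Qf_R\to0$ in $L^1$.

Now $Qf_R=U_R(y,\omega)$, where $y$ lists the normalized numbers of particles in finitely many intervals, and $\omega$ lists their boundary spins. Moreover $E_\rho[U_R\Psi(y)]\to0$ for bounded continuous $\Psi$. If $\vartheta>0$, the numbers of particles are tight and $\omega=0$ with high probability. Hence $U_R\to0$ in $L^1$.

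Let $\vartheta=0$. Write $\|Q'Qf_R\|_{1,\rho}=E_\rho[U_R(y,\omega)U_R'(y',\omega')]$, where $|U'_R|\le1$ and primes refer to the second partition. The indicators of the intervals involved are linearly independent. By the local limit theorem (G2), up to a vanishing error in total variation, $\omega$, $\omega'$ and $(y,y')$ are independent and $(y,y')$ is a discretized nondegenerate Gaussian vector. The density of this Gaussian with respect to the product of its two marginals can be approximated in $L^1$ by finite sums $\sum_i\Psi_i(y)\Psi_i'(y')$ of bounded continuous functions. Each summand contributes $o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contr}]
Fix $K$ and consider any sequence $R\to\infty$, $\rho_R$, $g_R$ as in the statement, with $\|g_R\|_p\le1$. It suffices to prove the bound along a subsequence, with $C$ independent of $K$ and of the sequence. We may thus assume the setting above, with $\vartheta^2\le CK$ and $g_R\to g=\sum_nI_n(g_n)$ weakly. Here $\|g\|_{L^p}\le1$ and $g_n$ is supported in $[-1,1]^n$.

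Tilting $\nu_\rho$ by $\exp\{\theta\mc Y_R(\mathbf 1_{[-1,1]})\}$ changes the chemical potential on $[-R,R]$. As $g_R$ is centered, (G1) shows that $g$ is orthogonal to $\mc E(\theta\mathbf 1_{[-1,1]})$ for all small $\theta$. Therefore
\begin{equation}\label{mass}
\int g_n=0\quad\text{for all }n\ge0\;.
\end{equation}

Let $\sigma=K^{1-\kappa}$ and $t=\sigma^2$. Cut $\pi_t$ off smoothly between $K/16$ and $K/8$ to get a kernel $\pi$ with $|\pi^{(i)}|\le C_i\sigma^{-1-i}$. On functionals of the noise in $[-1,1]$ define
$$
Bf=\sum_{n\le12p}I_n(\pi^{\otimes n}*f_n)\;.
$$
Convolution with $\pi_t$ has norm at most $C\sigma^{-1/2}$ from $L^2[-1,1]$ to $L^2$. Hence $\|\Pi_t-B\|_{L^2\to L^2}\le CK^{-3p}$. Since $\vartheta^2\le CK$, the Burkholder--Rosenthal inequality and induction on $n$ give
\begin{equation}\label{ros}
\|I_n(f)\|_{L^q}\le C_{n,q}K^{n/2}\|f\|_\infty\quad\text{if $f$ is supported in }[-K,K]^n\;.
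\end{equation}
So $B$ is bounded from $L^2$ to $L^{2p}$, uniformly in $K$. Interpolation between $L^2$ and $L^{2p}$ yields $\|\Pi_t-B\|_{L^p\to L^p}\le CK^{-3}$.

Expand $\pi^{\otimes n}(y-x)$ in $x$. The constant term vanishes by \eqref{mass}, and the $n$ first moments of $g_n$ are equal by symmetry. Writing $\mathbf 1=(1,\dots,1)$, we get
$$
\pi^{\otimes n}*g_n(y)=a_n\{\pi^{\otimes n}(y)-\pi^{\otimes n}(y-\mathbf 1)\}+O(\sigma^{-n-2})
$$
for some constants $a_n$. For $n=1$ we expand one order further. This adds a second difference of $\pi$ and leaves an error $O(\sigma^{-4})$. By \eqref{ros}, all the errors are $O(K^{-3+4\kappa})$ in $L^p$. Thus $\Pi_tg$ is within $CK^{-3+4\kappa}$ of the difference between a functional of the noise in $[-K/4,K/4]$ and its unit translate. By density we may take it to be a test functional $\Psi$.

By Lemma \ref{ws}, $P_Tg_R-(1-\tau_R)\Psi(\mc Y_R)$ converges in law to a variable of $L^p$ norm at most $CK^{-3+4\kappa}$. The norms converge as well, because $|P_Tg_R|^p$ is uniformly integrable. Indeed, by Lemma \ref{loc} it is enough to check this for $P_T^{K'R}g_R$ with $K'$ fixed. By (G2), $Q_{K'R}|g_R|^p\le C$. Hypercontractivity (G4) then bounds $P_T^{K'R}g_R$ in $L^{p'}$ for some $p'>p$, uniformly in $R$.

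Take $k_\rho=\sum_{0\le x<R}\tau_x\Psi(\mc Y_R)$, and replace $P_T$ by $P_T^m$ using Lemma \ref{loc}.
\end{proof}

The function $k_\rho$ depends on the density. Removing such a dependence by means of the empirical density is also a step in \cite{fuy,fgw}. Here a likelihood inequality does it at the cost of a constant.

\begin{lemma}\label{glue}
Let $u\in\mc F_m$. Suppose that whenever $|\lambda(\rho)|\le\log m$ there is $k_\rho$ with $k_\rho,\tau k_\rho\in\mc F_m$ and $\|u-(1-\tau)k_\rho\|_{p,\rho}\le a$. Then $u=(1-\tau)k+u'$, with $k,u'\in\mc F_{2m}$ and
$$
\|u'\|_p\le Ca\;,\qquad \Lip k+\|u'\|_\infty\le Cm\|u\|_\infty\;.
$$
\end{lemma}

\begin{proof}
Write $A_mu=S(\omega,\omega')$, where $\omega,\omega'$ are the configurations in the two halves of $\Lambda_{2m}$. Let $\mu_\lambda$ be the Gibbs measure on $m$ sites with free boundary. Let $V(\lambda)\asymp me^{-|\lambda|}$ be the variance of its number of particles $\nn$. By (G1), $\nu_\rho$ is comparable to $\mu_\lambda\otimes\mu_\lambda$ on $\Lambda_{2m}$.

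For $\lambda\in I=[-\log m,\log m]$, the hypothesis shows that $S$ is within $Ca$ in $L^p(\mu_\lambda\otimes\mu_\lambda)$ of a function of the form $f(\omega)-f(\omega')$. Define $v_\lambda(\omega)=\mu_\lambda(S(\omega,\cdot))-b(\lambda)$, with $b$ chosen so that $\mu_\lambda(\partial_\lambda v_\lambda)=0$. Differentiating $\mu_\lambda$ amounts to taking the covariance with $\nn$. Hence
\begin{gather*}
\|S-v_\lambda(\omega)+v_\lambda(\omega')\|_{L^p(\mu_\lambda\otimes\mu_\lambda)}\le Ca\;,\\
\|\partial_\lambda v_\lambda\|_{L^p(\mu_\lambda)}\le Ca\sqrt{V(\lambda)}\;,\qquad
|\partial_\lambda v_\lambda|\le C\|u\|_\infty V(\lambda)\;.
\end{gather*}

Let $\hat\lambda(\omega)$ maximize $\mu_\lambda(\omega)$ over $I$, and put $v(\omega)=v_{\hat\lambda(\omega)}(\omega)$. Fix $\lambda_0\in I$, and let $\mc H(\lambda)=\int_{\lambda_0}^\lambda(s-\lambda_0)V(s)\,ds$ be the entropy of $\mu_\lambda$ relative to $\mu_{\lambda_0}$. If $\lambda$ lies between $\lambda_0$ and $\hat\lambda(\omega)$, then
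$$
\log\frac{\mu_\lambda(\omega)}{\mu_{\lambda_0}(\omega)}=\mc H(\lambda)+(\lambda-\lambda_0)\{\nn(\omega)-\mu_\lambda(\nn)\}\ge\mc H(\lambda)\;.
$$
Set $z(\lambda)=\int_{\lambda_0}^\lambda\sqrt V$. Then $\mc H\ge cz^2$. Indeed both sides are comparable to their values for $m$ independent Bernoulli variables, and for one such variable the entropy dominates the squared Hellinger distance. By Minkowski's inequality,
$$
\|v-v_{\lambda_0}\|_{L^p(\mu_{\lambda_0})}\le\int_Ie^{-\mc H(\lambda)/p}\|\partial_\lambda v_\lambda\|_{L^p(\mu_\lambda)}\,d\lambda\le Ca\int_{\bb R}e^{-cz^2/p}dz\;.
$$
So $u'=S-v(\omega)+v(\omega')$ has $L^p$ norm at most $Ca$ for $\lambda_0\in I$. The same holds outside $I$, where $\mu_{\lambda_0}\le C\mu_{\pm\log m}$.

Flipping one site moves $\hat\lambda$ across an interval on which $\int V\le1$. Hence $\Lip v\le C\|u\|_\infty$, and $\|u'\|_\infty\le Cm\|u\|_\infty$. Finally $u-u'=(u-A_mu)+v(\omega)-v(\omega')$ equals $(1-\tau)k$, where $k\in\mc F_{2m}$ is a sum of $O(m)$ translates of $u$ and $v$ with bounded coefficients.
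\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Let $\beta=3-5\kappa$. For centered $g\in\mc F_R$ put
$$
\tn g_R=R^\beta\max\{\|g\|_p,\,N^{-\kappa}\|g\|_\infty\}\;.
$$
Fix a large $K$, depending only on $\kappa$ and the model, and let $R_\kappa=R(K)$.

\emph{One step.} Let $R_\kappa\le R\le N^{0.48}$ and $\tn g_R\le1$. Take $m,T$ as in Lemma \ref{contr}, and let $M$ be the first power of two above $R^2\log^2N$. Put $F_g=\int_0^TP_t^Mg\,dt$. Then
$$
g=-\mc LF_g+P_T^Mg+b^0\;,\qquad b^0=(\mc L-\mc L_M)F_g\;.
$$
The second bound of Lemma \ref{loc} shows that $b^0$ and $P_T^Mg-P_Tg$ are uniformly $O(N^{-30})$.

By Lemmas \ref{contr} and \ref{glue}, $P_T^mg=(1-\tau)k_g+u_0$, where $k_g\in\mc F_{2m}$ and $\Lip k_g\prec R^{-2}$. For $i\ge1$ with $2^im\le M$, let $u_i=(P_T^{2^im}-P_T^{2^{i-1}m})g$. Set
$$
R_0=4m,\quad\gamma_0=1;\qquad R_i=2^{i+1}m,\quad\gamma_i=\min(R_i,R_i^2/T)\quad(i\ge1)\;,
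$$
and $a_i=2^{-i-3}R_i^{-\beta}$. Each $u_i$ is centered and belongs to $\mc F_{R_i/2}$. If $K$ is large, then
$$
\|u_i\|_p\le a_ie^{-c\gamma_i}\;.
$$
For $i=0$ this holds because $\beta<3-4\kappa$. For $i\ge1$ it follows from Lemma \ref{loc}, since $\gamma_i\ge2^iK^{2\kappa}$.

We now truncate. The event $B_i=\{|u_i|>N^\kappa a_i\}$ has probability at most $N^{-30}e^{-c\gamma_i}$ under every $\nu_\rho$. Let $b_i=(1-Q_{R_i})(u_i\mathbf 1_{B_i})$ and $g_i=u_i-b_i$. Both are centered, and $|Q_{R_i}(u_i\mathbf 1_{B_i})|\le a_i$ by (G2). With $b_g=b^0+\sum_ib_i$ we obtain
\begin{equation}\label{step}
g=-\mc LF_g+(1-\tau)k_g+\sum_ig_i+b_g\;,\qquad\sum_i\tn{g_i}_{R_i}\le\frac12\;.
\end{equation}

By \eqref{le1} with $\gamma=c\gamma_i$, $\av{\mathbf 1_{B_i}}\le CR_i^3/(\gamma_iN^2)$. We have $\|u_0\|_\infty\prec R^{-2}$. For $i\ge1$ we have $\|u_i\|_\infty\prec R^{-3}$ and $R_i^3/\gamma_i\prec R^4$. There are $O(\log N)$ indices $i$. Using also \eqref{delta} with a box of size of order $N$, we get
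\begin{equation}\label{bad}
\av{b_g}\prec RN^{-2}\;,\qquad\delta_\rho(b_g)\prec N^{-5}\;.
\end{equation}

Clearly $\|F_g\|_\infty\prec1$. To bound $\mc C(A_LF_g)$, let $V=\tau_xA_Lg$. Up to $O(T\|g\|_\infty+N^{-20})$, the Dynkin martingale of $\tau_xA_LF_g$ at time $N^2$ equals
$$
\int_0^{N^2}\{V(\eta_{s+T})-P_TV(\eta_s)\}\,ds\;.
$$
Values of the integrand at times more than $T$ apart are orthogonal. So its second moment is at most $2T\int_0^{N^2}\bb E V(\eta_{s+T})^2ds$. Average over $x$ and use \eqref{le2}, enlarging the box to size $\log^2N$ if necessary. Since $R^2\le N$,
\begin{equation}\label{mart}
\av{\mc C(A_LF_g)}\prec R^{-3}/L\;.
\end{equation}

\emph{Iteration.} Apply \eqref{step}, after normalization, to each $g_i$ with $R_i\le\bar R$, and repeat. The procedure stops because the scales increase. The norms $\tn\cdot$ of all the functions encountered add up to at most $2$. Let $F$ and $k$ be the sums of the resulting terms $F_g$ and $k_g$. Then (b) is clear, and (a) follows from \eqref{mart}.

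The remainder $\ee$ consists of the terms $b_g$ and of functions $g'\in\mc F_{R'}$ with $\bar R<R'\le N$ and $\|g'\|_\infty\prec R'^{-3}\tn{g'}_{R'}$. The former are bounded by \eqref{bad}, the latter by \eqref{delta} and \eqref{le2}. This gives (c).
\end{proof}

From now on $F,k,\ee$ denote the decomposition \eqref{fd} obtained by applying Proposition \ref{dec} to a constant multiple of $j$, with $\bar R=N^{0.48}$. We write $F^0$ for the function $F$ obtained with $\bar R=N^{0.01}$.

\begin{proof}[Proof of Proposition \ref{pD}]
By (b) and (G5), $|\tilde k''|\prec1$. By (c) and Lemma \ref{ident},
\begin{equation}\label{kD}
|\tilde k'-D|\prec N^{-0.72}\chi^{-1/2}\;.
\end{equation}
Let $\rho,\rho'$ be at distance at least $s=|\rho-\rho'|$ from $\{0,1\}$. Choose $N$ with $N^{-0.48}$ of order $s$. Then $|D(\rho)-D(\rho')|\prec s$, that is, $|D(\rho)-D(\rho')|\le Cs^{1-C'\kappa}$. Chaining over dyadic distances to the endpoints extends this to all pairs. As $\kappa$ is arbitrary, Lemma \ref{ident} completes the proof.
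\end{proof}

\section{Nonequilibrium Fluctuations of the Current}\label{sec5}

Let $\alpha=1-\kappa$, let $N^{2/3}/2<\ell\le N^{2/3}$, and put $\omega_x=e^{-|x|/N}$. Define
$$
\|V\|_*=\max_{L\le N}\frac LN\,\av{A_LV}\;.
$$
By \eqref{kD} we may normalize $k$ so that $|\tilde k-\Phi|\prec N^{-0.72}$. Proposition \ref{dec} gives
\begin{equation}\label{ee}
\av{A_\ell\ee}+\|\ee\|_*\prec N^{-0.52}/N\;.
\end{equation}
We begin with a Boltzmann--Gibbs principle. Its proof doubles the size of the boxes, as in \cite{gj}.

\begin{lemma}\label{bg}
The function $Y=A_\ell k-\Phi(\eta^\ell)$ satisfies $\av{Y^2}\prec N^{-2/3}$. Moreover $Y=-\mc LF^1+Y^1$, with
$$
\|Y^1\|_*\prec N^{-0.52}\;,\qquad\|F^1\|_\infty\prec N^{0.3}\;,\qquad\av{\mc C(A_LF^1)}\prec N^{0.6}/L\;.
$$
\end{lemma}

\begin{proof}
By Proposition \ref{dec}(b), it suffices to treat $Y_V=A_\ell V-\tilde V(\eta^\ell)$, where $V\in\mc F_R$, $R\le CN^{0.48}$ and $\Lip V\le R^{-2}$. By (G5) and Gaussian concentration (G1), $\|e^{c\ell Y_V^2}\|_1\le C$. So \eqref{le1} gives
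\begin{equation}\label{YV}
\av{Y_V^2}\le CN^{-2/3}\;.
\end{equation}

Let $m_0$ be the first power of two above $\max(R^{5/4},N^{0.1})$. Consider the centered functions
$$
U=A_{m_0}V-Q_{m_0}V\;,\qquad V_m=\tfrac12(\tau_{-m/2}+\tau_{m/2})Q_mV-Q_{2m}V\;,\quad m_0\le m<\ell\;.
$$
By telescoping, $A_\ell V-Q_\ell V$ is the sum of an average of translates of $U$ and of an average of translates of each $V_m$. By (G3), $Q_mV=\tilde V(\eta^m)+O(1/m)$ for $m\ge m_0$. In particular $Q_\ell V-\tilde V(\eta^\ell)=O(N^{-2/3})$. Since $|\tilde V''|\le C$, also
$$
|V_m|\le C\{m^{-1}+(\tau_{-m/2}\eta^m-\tau_{m/2}\eta^m)^2\}\;.
$$
Thus \eqref{le3} applies with $a=C/m$, and
$$
\|V_m\|_*\le C\{(mN)^{-1/2}+m^{1/2}/N\}\le CN^{-0.55}\;.
$$

It remains to treat $U$, which is bounded by $1/R$. If $R\ge N^{0.08}$, then \eqref{le2} gives
$$
\|U\|_*\le C\{R^{-3/8}N^{-1/2}+R^{7/8}/N\}\le CN^{-0.53}\;.
$$
Otherwise $m_0\le2N^{0.1}$, and we apply Proposition \ref{dec} to $(2m_0)^{-3}U$ with $\bar R=N^{0.48}$. The resulting gradient and remainder have $\|\cdot\|_*\prec1/N$, by (b) and (c). Multiplying by $(2m_0)^3$ gives the assertion.
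\end{proof}

Fix any initial configuration. Until the end of the proof of Theorem \ref{t1}, let
$$
v_t=S_th_0\;,\qquad\rho=\partial_xv\;,\qquad w_t=h_t-v_t\;.
$$
We let $A_\ell$ act also on functions of $x$, and define
$$
\bar v(x)=A_\ell\int_{x-1/2}^{x+1/2}v\;,\qquad\bar\rho(x)=\bar v(x)-\bar v(x-1)\;,\qquad\Delta(x)=\tau_x\eta^\ell-\bar\rho(x)\;.
$$
The corrected error $\bar w(x)=A_\ell h(x)-\tau_xA_\ell F-\bar v(x)$ satisfies
\begin{equation}\label{wbar}
|\bar w-A_\ell w|\prec1\;,\qquad|\bar w(x)-\bar w(x-1)-\Delta(x)|\prec1/\ell\;.
\end{equation}
By \eqref{fd} and \eqref{pde},
\begin{equation}\label{sde}
d\bar w(x)=\{\mc J(x+1)-\mc J(x)-\tau_xA_\ell\ee\}\,dt-dA_\ell M(x)\;.
\end{equation}
Here $M(x)$ is the martingale part of $J_{x,x+1}+\tau_xF$, and
\begin{equation}\label{flux}
\begin{aligned}
\mc J(x)&=\tau_xA_\ell k-A_\ell[\Phi(\rho)](x-\tfrac12)\\
&=\Phi(\tau_x\eta^\ell)-\Phi(\bar\rho(x))+\tau_xY+O(\epsilon_t)\;.
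\end{aligned}
\end{equation}
By (P2) we may take $\epsilon_t=\min(1,\ell/\sqrt t)^{1+\alpha}+\min(1,1/\sqrt t)$, so that $\int_0^{N^2}\epsilon_t^2dt\le C\ell^2$.

\begin{lemma}\label{energy}
Uniformly in $\eta$, $\;N^{-3}\,\bb E_\eta\int_0^{N^2}\sum_x\omega_x\Delta_t(x)^2dt\prec N^{-0.52}$.
\end{lemma}

\begin{proof}
Let $\varsigma$ be the first time at which $|\bar w(0)|\ge N$. By \eqref{wbar}, $\bar w$ is $2$-Lipschitz, so $|\bar w(x)|\le N+2|x|$ before $\varsigma$. Apply It\^o's formula to $\sum_x\omega_x\bar w(x)^2$. Since $\Phi'\ge c$, summation by parts bounds the contribution of $\mc J$ to the drift by
$$
\sum_x\omega_x\Big\{-c\Delta(x)^2+C\big[\tau_xY^2+\epsilon_t^2+\|F\|_\infty^2\ell^{-2}+N^{-2}\bar w(x)^2\big]\Big\}\;.
$$
Up to time $\varsigma\wedge N^2$, the term $\ee$ contributes at most $CN^4\av{A_\ell\ee}$ in expectation. The quadratic variation contributes $\prec N^3/\ell$, by Proposition \ref{dec}(a) and the orthogonality of the martingales of distinct currents. By \eqref{ee}, Lemma \ref{bg} and Gronwall's inequality,
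$$
\bb E_\eta\sum_x\omega_x\bar w_{\varsigma\wedge N^2}(x)^2+\bb E_\eta\int_0^{\varsigma\wedge N^2}\sum_x\omega_x\Delta_t(x)^2dt\prec N^{3-0.52}\;.
$$
On $\{\varsigma\le N^2\}$ the first sum is at least $cN^3$, so this event has probability $\prec N^{-0.52}$. As $|\Delta|\le1$, the lemma follows.
\end{proof}

Fix $\varepsilon\in(0,1)$, $t\in[\varepsilon,1]$ and $\varphi\in C_c^\infty(\bb R)$. Let $\rho^N(s,y)=\rho(sN^2,Ny)$, and let $G$ solve
$$
\partial_sG+\partial_y\{D(\rho^N)\partial_yG\}=0\quad\text{on }[\varepsilon,t]\;,\qquad G(t,\cdot)=\varphi\;.
$$
For $x\in\bb Z$ let $G_x(s)$ be the integral of $G(s,\cdot)$ over $[(x-\frac12)/N,(x+\frac12)/N]$. Put
$$
\mc W_s(G)=N^{-1/2}\sum_xG_x(s)\,A_\ell w_{sN^2}(x)\;.
$$

\begin{proposition}\label{lin}
There is a martingale $\mc M_s(G)$, $\varepsilon\le s\le t$, starting at $0$ and with uniformly vanishing jumps, such that
\begin{align*}
\mc W_t(G)&=\mc W_\varepsilon(G)+\mc M_t(G)+o(1)\;,\\
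\langle\mc M(G),\mc M(G')\rangle_s&=2\int_\varepsilon^s\!\!\int GG'\,(\chi D)(\rho^N)+o(1)\;.
\end{align*}
Here $G'$ is any other function of the same kind. The errors vanish in $L^1$ as $N\to\infty$, uniformly in $\eta$ and in the times.
\end{proposition}

\begin{proof}
Constants may depend on $\varepsilon$ and $\varphi$. Call a deterministic family $\phi_x(s)$ \emph{regular} if
$$
|\phi_x|\le C\omega_x\;,\qquad|\phi_{x+y}-\phi_x|\le C(|y|/N)^\alpha\omega_x\quad\text{for }|y|\le N\;.
$$
The operator $A_L-A_{2L}$ is $A_L$ times an average of operators $1-\tau_y$ with $|y|\le L$. Telescoping therefore gives
$$
\sum_x\phi_x\tau_xV=\sum_{L\le N}\sum_x\phi_x^L\,\tau_xA_LV\;,\qquad|\phi_x^L|\le C(L/N)^\alpha\omega_x\;.
$$
Let $M^f$ denote the Dynkin martingale of $f$. For integrals over subintervals of $[0,N^2]$ we deduce
\begin{equation}\label{test}
\begin{aligned}
\bb E_\eta\int\Big|\sum_x\phi_x\tau_xV\Big|&\prec N^3\|V\|_*\;,\\
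\bb E_\eta\Big(\int\sum_x\phi_x\,dM^{\tau_xV}\Big)^2&\prec N^3\max_{L\le N}L\,\av{\mc C(A_LV)}\;.
\end{aligned}
\end{equation}

Let $\phi_x=N^2(G_x-G_{x-1})$, and let $\psi_x$ be the value of $D(\rho^N)\partial_yG$ at $(x-\frac12)/N$. By (P2), the families $NG_x$, $\phi_x$ and $\psi_x$ are regular, and
$$
\partial_sG_x=\psi_x-\psi_{x+1}\;,\qquad\psi_x=D(\bar\rho(x))\phi_x+O\big((\ell/N)^\alpha\omega_x\big)\;.
$$
By \eqref{sde}, the drift of $\sum_xG_x\bar w(x)$ per unit of microscopic time is
$$
N^{-2}\sum_x\big\{\psi_x[\bar w(x)-\bar w(x-1)]-\phi_x\mc J(x)\big\}-\sum_xG_x\tau_xA_\ell\ee\;.
$$
We claim that its time integral is $\prec N^{0.48}$ in $L^1$. For the last sum this follows from \eqref{test} and \eqref{ee}. By \eqref{wbar} and \eqref{flux}, the expression in braces equals $-\phi_x\tau_xY$ up to an error $\prec\omega_x\{|\Delta(x)|^{1+\alpha}+N^{-2/3}\}$. Lemma \ref{energy} controls this error.

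Now write $Y=Y^1-\mc LF^1$. The term $Y^1$ is controlled by \eqref{test}. For $\mc LF^1$ use Dynkin's formula. In microscopic time the derivative of $\phi_x$ is a second difference of $\psi$, hence $O(N^{-\alpha}\omega_x)$. So the finite variation terms are $\prec N^{0.3}$, and the martingale is $\prec N^{-0.2}$ by \eqref{test}. The claim follows.

By \eqref{test} and Proposition \ref{dec}(a), replacing $F$ by $F^0$ in $M$ changes the martingale part of $\sum_xG_x\bar w(x)$ by $\prec N^{1/2-0.015}$ in $L^2$. Let $\mc M(G)$ be the martingale after this replacement, divided by $\sqrt N$. With \eqref{wbar}, the first assertion is proved.

The function $F^0$ depends on $\prec N^{0.02}$ sites. Thus an exchange at the bond $b$ makes $\mc M(G)$ jump by
$$
-N^{-3/2}\big\{G(s,b/N)\,\tau_b\Theta_{F^0}+O(N^{-0.3}\omega_b)\big\}\;.
$$
The covariation is therefore $N^{-3}\int\sum_b(GG')(\cdot,b/N)\,\tau_bq+o(1)$, where $q=\cc\,\Theta_{F^0}^2\prec N^{0.04}$. By the regularity of $GG'$ we may replace $q$ by $A_\ell q$. By \eqref{YV}, applied to a multiple of $q$, we may then replace it by $\tilde q(\eta^\ell)$, at a cost $\prec N^{0.08-1/3}$. Lemma \ref{ident} and Proposition \ref{dec}(c) show that $\tilde q\to2\chi D$ uniformly. Finally Lemma \ref{energy} replaces $\eta^\ell$ by $\rho^N$.
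\end{proof}

To pass from averages to single points we restart the process, which is possible because all estimates are uniform in the initial configuration. For $q\ge1$ let
$$
\mc A_q(T)=\sup_{\eta,\,x,\,t\le T}(1+t)^{-1/4}\big(\bb E_\eta|w_t(x)|^q\big)^{1/q}\;.
$$
This is finite for each $T$, because the rates are bounded.

\begin{lemma}\label{hol}
There is $\gamma>0$ with the following property. Let $t\le t'\le T\le N^2$ and $1\le z\le N$, with $|x-x'|\le z$ and $t'-t\le z^2$. Then
$$
\big(\bb E_\eta|w_t(x)-w_{t'}(x')|^q\big)^{1/q}\le C\mc A_q(T)\sqrt N\,(z/N)^\gamma\;.
$$
\end{lemma}

\begin{proof}
Let $s=zN$. If $t\le s$, each of the two terms has norm at most $C\mc A_q(T)s^{1/4}$, which suffices. Otherwise put $t_0=t-s$. By (P2),
$$
w_{t'}(x')=\{h_{t'}-S_{t'-t_0}h_{t_0}\}(x')+\int\Gamma_a(t',x';t_0,y)\,w_{t_0}(y)\,dy\;,
$$
and likewise for $w_t(x)$, with the same random coefficient $a$. By the Markov property the first term has norm at most $C\mc A_q(T)s^{1/4}$. By (P1), the difference of the two kernels is bounded by a deterministic function of integral $C(z/\sqrt s)^{\gamma_0}$. Since $z/\sqrt s=(z/N)^{1/2}$, Minkowski's inequality concludes.
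\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $T'\le T$ be large, $N=\lceil\sqrt{T'}\,\rceil$ and $t=T'/N^2$. By translation invariance assume $x\in[0,1]$. Take for $\varphi$ a probability density supported in $[-\varepsilon,\varepsilon]$. Then $G_x\ge0$ and $\sum_xG_x=1$ at all times. By Lemma \ref{hol} and the definition of $\mc A_1$, for $N\ge N(\varepsilon)$,
$$
\bb E_\eta|N^{-1/2}w_{T'}(x)-\mc W_t(G)|+\bb E_\eta|\mc W_\varepsilon(G)|\le C(\varepsilon^\gamma+\varepsilon^{1/4})\mc A_1(T)\;,
$$
with $C$ independent of $\varepsilon$. Proposition \ref{lin} gives $\bb E_\eta|\mc W_t(G)-\mc W_\varepsilon(G)|\le C_\varepsilon$. For small $\varepsilon$ we obtain $\mc A_1(T)\le\mc A_1(T)/2+C$. Hence $\sup_T\mc A_1(T)<\infty$.

Now fix $t,x$ and consider the adapted process $U_s=S_{t-s}h_s(x)$, $0\le s\le t$. Its jumps are at most $1$, by (P2). By the strong Markov property, for every stopping time $\varsigma\le t$, the conditional expectation of $|U_t-U_\varsigma|$ given the past is at most $C(1+t)^{1/4}$. The John--Nirenberg inequality for adapted processes \cite[Chapter VI]{dm} states that these two bounds imply $\bb E_\eta\exp\{c(1+t)^{-1/4}|U_t-U_0|\}\le2$. This is the theorem.
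\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By scaling we may take $t\le1$. By the Skorokhod representation and conditioning, we may assume that the initial configurations are deterministic and that $\zeta^N\to\zeta$ in $C_*$. Write
$$
Z^N(t,x)=N^{-1/2}w_{tN^2}(Nx)+\sqrt N\big\{S_t(u_0^N+N^{-1/2}\zeta^N)-S_tu_0^N\big\}(x)\;.
$$
The second term solves a linear equation as in (P2), with initial value $\zeta^N$. Its coefficient converges to $D(\partial_xS_tu_0)$, locally uniformly on $t>0$. By (P3) this term converges to $\int\Gamma(t,x;0,y)\zeta(y)dy$.

The first term vanishes at $t=0$. By Theorem \ref{t1}, Lemma \ref{hol} holds for every $q$ with $\mc A_q$ bounded. Kolmogorov's criterion gives tightness of the interpolation of this term from integer microscopic times and sites. On compact sets the interpolation error is $O(N^{-1/2}\log N)$ with high probability, since the rates are bounded. So the sequence is tight, with continuous limits.

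To identify a limit point, test it against $\varphi_1,\dots,\varphi_n\in C_c^\infty$ at positive times $t_1,\dots,t_n$. By tightness these variables differ by $o(1)$ from the corresponding $\mc W_{t_i}(G^i)$. By Theorem \ref{t1}, $\mc W_\varepsilon(G^i)=O(\varepsilon^{1/4})$ in $L^1$. By (P3), $G^i(s,y)\to\int\varphi_i(x)\Gamma(t_i,x;s,y)dx$. Proposition \ref{lin} and the martingale central limit theorem show that the $\mc M_{t_i}(G^i)$ are asymptotically jointly Gaussian. As $\varepsilon\to0$, their covariances converge to those of the stochastic integral in $Z$.
\end{proof}

\section{Central Limit Theorem for the Tagged Particle}\label{sec6}

We prove Theorem \ref{t3}. Here again $\rho=\partial_xS_tu_0$. Since $u_0$ is not constant, the lower bound in (P1) shows that $\rho>0$ for $t>0$. Also $S_tu_0$ has the same limits at $\pm\infty$ as $u_0$. Hence $x_t$ is well defined and continuous.

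Let $I\subset(0,\infty)$ be compact. By (P3), $x_t^N\to x_t$ uniformly on $I$, and $\partial_xS_tu_0^N\to\rho$ locally uniformly. Because particles keep their order,
\begin{equation}\label{tag}
h_t(X_t)=0\quad\text{for all }t\ge0\;.
\end{equation}
By Theorem \ref{t2}, $N^{-1}h_{tN^2}(Nx)\to S_tu_0(x)$ locally uniformly in probability. For each $\varepsilon>0$, the limit is negative at $x_t-\varepsilon$ and positive at $x_t+\varepsilon$, uniformly on $I$. As the height is nondecreasing, $\sup_I|X_{tN^2}/N-x_t|\to0$ in probability. This is the law of large numbers.

By \eqref{tag}, the identity $S_tu_0^N(x_t^N)=0$ and the mean value theorem,
\begin{equation}\label{mv}
\partial_xS_tu_0^N(y_t^N)\;\frac{X_{tN^2}-Nx_t^N}{\sqrt N}=-Z^N\big(t,X_{tN^2}/N\big)
\end{equation}
for some $y_t^N$ between $x_t^N$ and $X_{tN^2}/N$. Theorem \ref{t2} and the law of large numbers give the central limit theorem on $I$.

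Assume finally that $(u_0^N)'\ge c$ near the origin. By (P1), $\partial_xS_tu_0^N\ge c'>0$ on a fixed neighborhood of $(0,0)$, and by (P2), $|x_t^N|\le C\sqrt t$ for small $t$. So the law of large numbers and \eqref{mv} extend to $t=0$. For small $\varepsilon$, with probability tending to one, the rescaled position is bounded on $[0,\varepsilon]$ by $C\sup_{t\le\varepsilon}|Z^N(t,X_{tN^2}/N)|$. Since $Z$ is continuous and $Z(0,0)=0$, this vanishes in probability as $N\to\infty$ and then $\varepsilon\to0$. The same is true of $\sup_{t\le\varepsilon}|W_t|$. \qed

\section{Appendix}

We state the classical results used above. Finite volume measures are taken on an interval of $m$ sites, with free or arbitrary boundary condition, and $\nn$ is the number of particles. All constants are uniform in the boundary condition and in $\lambda$.

\smallskip\noindent{\bf (G1)} The measures $\nu_\rho$ are $r$-step Markov chains. Their kernels on blocks of $r$ sites are comparable to Bernoulli measures, uniformly in $\lambda$. The transfer matrix then gives the following.
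\begin{itemize}
\item $\chi\asymp\rho(1-\rho)\asymp e^{-|\lambda|}$, and $\nn$ has mean $m\rho+O(1)$ and variance $\asymp m\chi$.
\item Finite volume measures have densities bounded above and below with respect to $\nu_\rho$. On the sites at distance at least $n$ from the ends, the density is $1+O(e^{-cn})$.
\item For $f\in\mc F_m$, the variance of $f$ is at most $Cm\chi(\Lip f)^2$, and $E_\rho e^{f-\tilde f(\rho)}\le e^{Cm(\Lip f)^2}$.
\item Normalized linear statistics on scale $R$ are asymptotically Gaussian if $R\chi\to\infty$, and Poisson if $R\rho$ has a finite positive limit. In both cases their exponential moments converge.
\end{itemize}

\smallskip\noindent{\bf (G2)} Given the sites outside $(r+1)\bb Z$, the remaining ones are independent, with variances $\asymp\chi$. So if $f$ does not depend on some subinterval of $m/8$ sites, then $|E[fe^{i\theta\nn}]|\le e^{-cm\chi\theta^2}E|f|$ for $|\theta|\le\pi$. This yields the local limit theorem for $\nn$ as $m\chi\to\infty$, jointly for finitely many disjoint intervals. Moreover $P[\nn=n_0]\ge c(m\chi)^{-1/2}$ if $E\nn=n_0\in\{1,\dots,m-1\}$; see \cite{cm,y}. Consequently $Q_{2R}|f|\le C\|f\|_1$ for $f\in\mc F_R$.

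\smallskip\noindent{\bf (G3)} (Equivalence of ensembles \cite{cm}.) If $f\in\mc F_R$ and $R\le m^{4/5}$, then $|Q_mf-\tilde f(\eta^m)|\le C(R/m)\osc f$.

\smallskip\noindent{\bf (G4)} (Logarithmic Sobolev inequality \cite{y,cmr}.) Every canonical Gibbs measure on an interval of $m$ sites satisfies $\mathrm{Ent}(f^2)\le Cm^2\sum_bE(\nabla_bf)^2$. The mixing hypothesis of \cite{cm,cmr,y} holds by (G1). In particular $\mc L_m$ has spectral gap at least $cm^{-2}$, and $P_t^m$ is a contraction from $L^p$ to $L^{p'}$ of each canonical measure when $p'-1=(p-1)e^{ct/m^2}$.

\smallskip\noindent{\bf (G5)} For $f\in\mc F_R$, $|\tilde f'|\le CR\Lip f$ and $|\tilde f''|\le CR^2\Lip f$.

To see this, use the parameter $s=e^\lambda/(1+e^\lambda)$; the map $s\mapsto\rho$ is a diffeomorphism of $[0,1]$. A word $\omega$ of length $R$ has probability $s^{\nn}(1-s)^{R-\nn}e^{-H(\omega)}a_s(\omega)z_s^{-R}$. Here $z_s$ and $a_s$ are positive and smooth on $[0,1]$, and $a_s$ depends only on the ends of $\omega$. If $R\chi\ge1$, the $i$-th derivative of this probability, divided by the probability, has $L^2$ norm $O((R/\chi)^{i/2})$ for $i=1,2$. The variance bound in (G1) then gives the claim. If $Rs\le C$, differentiate directly and use $|f-f(0)|\le\nn\Lip f$. The case $R(1-s)\le C$ is symmetric.

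\smallskip
For the next statements we refer to Aronson \cite{ar} and Lieberman \cite{li}.

\smallskip\noindent{\bf (P1)} Let $a(t,x)$ be measurable with $c\le a\le C$. The fundamental solution $\Gamma_a$ of $\partial_t-\partial_xa\partial_x$ has unit mass in each space variable and satisfies two-sided Gaussian bounds. It represents the unique weak solution of at most exponential growth. There is $\gamma_0>0$ such that, for $t'\ge t$ and $z=\max(|x-x'|,\sqrt{t'-t})\le\sqrt{t-s}$,
$$
|\Gamma_a(t,x;s,y)-\Gamma_a(t',x';s,y)|\le C\Big(\frac z{\sqrt{t-s}}\Big)^{\gamma_0}\frac{e^{-c(x-y)^2/(t-s)}}{\sqrt{t-s}}\;.
$$

\smallskip\noindent{\bf (P2)} If $a$ is parabolically H\"older of order $\alpha$, solutions satisfy local $C^{1+\alpha}$ estimates, up to the initial time when the data are smooth. By Proposition \ref{pD}, equation \eqref{pde} has a unique solution in $\mc U$, and $S_t$ commutes with diffusive scaling. Its density solves the equation in (P1) with $a=D(\rho)$. It is parabolically Lipschitz near time $t$, with constant $Ct^{-1/2}$.

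The difference of two solutions of \eqref{pde}, with densities $\rho_1,\rho_2$, solves the equation in (P1) with $a=\int_0^1D(\theta\rho_1+(1-\theta)\rho_2)\,d\theta$. Hence $S_t$ is a contraction for the uniform distance, and $|S_tu_0-u_0|\le C\sqrt t$.

\smallskip\noindent{\bf (P3)} If coefficients as in (P1) converge almost everywhere and the initial data converge in $C_*$, then the solutions converge locally uniformly on $[0,\infty)\times\bb R$. Indeed (P1) gives equicontinuity, the energy inequality gives weak compactness of the gradients, and the limit is identified by uniqueness. Similarly, if $u_0^N\to u_0$ pointwise in $\mc U$, then $S_tu_0^N\to S_tu_0$ locally uniformly. By (P2) the densities converge locally uniformly on $t>0$.

\begin{thebibliography}{99}

\bibitem{ar} D. G. Aronson, Non-negative solutions of linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.

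\bibitem{a} R. Arratia, The motion of a tagged particle in the simple symmetric exclusion system on $\bb Z$, Ann. Probab. 11 (1983), 362--373.

\bibitem{al} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{b} C. Bernardin, Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures, Stochastic Process. Appl. 101 (2002), 43--68.

\bibitem{cm} N. Cancrini, F. Martinelli, Comparison of finite volume canonical and grand canonical Gibbs measures under a mixing condition, Markov Process. Related Fields 6 (2000), 23--72.

\bibitem{cmr} N. Cancrini, F. Martinelli, C. Roberto, The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited, Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002), 385--436.

\bibitem{cy} C.-C. Chang, H.-T. Yau, Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium, Comm. Math. Phys. 145 (1992), 209--234.

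\bibitem{dm} C. Dellacherie, P.-A. Meyer, \emph{Probabilities and Potential B}, North-Holland, 1982.

\bibitem{efx} D. Erhard, T. Franco, T. Xu, Nonequilibrium joint fluctuations for current and occupation time in the symmetric exclusion process, Electron. J. Probab. 29 (2024), no. 76.

\bibitem{f} J. Fritz, On the diffusive nature of entropy flow in infinite systems, Comm. Math. Phys. 133 (1990), 331--352.

\bibitem{fgw} T. Funaki, C. Gu, H. Wang, Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process, arXiv:2404.12234.

\bibitem{fuy} T. Funaki, K. Uchiyama, H.-T. Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, IMA Vol. Math. Appl. 77 (1996), 1--40.

\bibitem{gj} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, arXiv:1309.5120.

\bibitem{g} M. I. Gordin, The central limit theorem for stationary processes, Dokl. Akad. Nauk SSSR 188 (1969), 739--741.

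\bibitem{jlqy} E. Janvresse, C. Landim, J. Quastel, H.-T. Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes, Ann. Probab. 27 (1999), 325--360.

\bibitem{jl} M. D. Jara, C. Landim, Nonequilibrium central limit theorem for a tagged particle in symmetric simple exclusion, Ann. Inst. H. Poincar\'e Probab. Statist. 42 (2006), 567--577.

\bibitem{jm} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{kl} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{klr} V. Konarovskyi, T. Lehmann, M.-K. von Renesse, Dean--Kawasaki dynamics: ill-posedness vs. triviality, Electron. Commun. Probab. 24 (2019).

\bibitem{kms} P. L. Krapivsky, K. Mallick, T. Sadhu, Tagged particle in single-file diffusion, J. Stat. Phys. 160 (2015), 885--925.

\bibitem{ls} C. Landim, S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

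\bibitem{li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{ps} M. Peligrad, S. Sethuraman, On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion, ALEA 4 (2008), 245--255.

\bibitem{ts} K. Tsunoda, Fluctuations of all tagged particles in the one-dimensional symmetric simple exclusion process, arXiv:2612.28007.

\bibitem{vr} A. Vandenberg-Rodes, A limit theorem for particle current in the symmetric exclusion process, arXiv:1002.4148.

\bibitem{vy} S. R. S. Varadhan, H.-T. Yau, Diffusive limit of lattice gas with mixing conditions, Asian J. Math. 1 (1997), 623--678.

\bibitem{y} H.-T. Yau, Logarithmic Sobolev inequality for lattice gases with mixing conditions, Comm. Math. Phys. 181 (1996), 367--408.

\end{thebibliography}

\end{document}
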